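\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\title[Limit Distributions on Typical Surfaces]
{Limit Distributions for Horocycle Flows\\ on Typical Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bufetov and Forni showed that, for a function supported on the principal series, the laws of the normalized ergodic integrals of a horocycle flow follow an orbit of a linear flow on a torus. They conjectured that there is no limit distribution and, more precisely, that limit distributions exist along a sequence of times only if the toral orbit converges along it.

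We prove both statements for almost every closed hyperbolic surface of any genus $g\geq 3$, simultaneously for all functions covered by their theorem. The second statement fails on every surface with a non-trivial automorphism, hence on every surface of genus $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Outline of the main results.}

This paper concerns the existence of limit distributions for ergodic integrals of the horocycle flow on a closed hyperbolic surface.

For functions supported on the principal series, Bufetov and Forni \cite[Theorem~1.5]{BF} proved that the law of the normalized integral up to time $T$ is asymptotic to a law $P_{\theta(T)}$. Here $\theta(T)$ moves on a torus, in general of infinite dimension. If $\theta(T_j)$ converges, the laws at the times $TT_j$ therefore converge for all $T\in(0,1]$. They conjectured that the limit does not exist otherwise.

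We show that this conjecture holds for almost every surface of genus $g$ if and only if $g\geq3$. The exceptional set of surfaces does not depend on the function, and the function needs only the finite Sobolev regularity assumed in \cite{BF}. On such a surface there is no limit distribution, even along a set of times of positive logarithmic density.

The obstruction is the third moment. The third moment of a Bufetov--Forni cocycle is non-zero as soon as the cube of the corresponding Laplace eigenfunction has non-zero integral. If moreover the frequencies of the toral flow are rationally independent, then the skewness of $P_\theta$ is a function on the torus with no periods. Most of the work goes into proving that a typical surface satisfies these two conditions for \emph{all} of its eigenfunctions.

Two questions are not settled here. We do not know whether a limit as $T\to+\infty$ can exist for some smooth function on an exceptional surface, or in genus $2$. Nor do we prove that $\theta\mapsto P_\theta$ is injective: our converse to the theorem of Bufetov and Forni uses the family of times $TT_j$, and not only $T=1$.

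\subsection{Historical remarks.}

The asymptotics of horocycle ergodic integrals were found by Flaminio and Forni \cite{FF}, and the limit theorems are due to Bufetov and Forni \cite{BF}. For finitely many rationally independent frequencies, \cite[Corollary~1.5]{BF} relates the existence of limits to a rotational symmetry of the cocycles, but does not exclude that symmetry. Ravotti \cite{Ra} gave a new proof of the limit theorems, and recorded the absence of a limit in the principal series as an open problem. Our computation of third moments rests on the uniqueness of invariant trilinear forms, in the form used by Bernstein and Reznikov \cite{BR}.

Genericity theorems for the spectrum of a Riemannian metric go back to Uhlenbeck \cite{Uh}; see \cite{FHL} for recent results on sums of eigenvalues and products of eigenfunctions. They use perturbations which do not preserve constant curvature. We know of no published proof of the statement that we need in Teichm\"uller space, so we give one.

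The method of following eigenvalues as geodesics are pinched is due to Wolpert \cite{W1}, \cite{W2}. Judge \cite{Ju} proved that analytic eigenvalue branches then have limits, and our Lemma~\ref{lem:variation} is a version of this fact. The use of a pairing with Eisenstein series to destroy cusp forms is due to Phillips and Sarnak \cite{PS}. Hillairet and Judge \cite{HJ} used degeneration to exclude embedded eigenvalues for generic hyperbolic triangles with a cusp. The comparison of small eigenvalues with those of a graph is classical; see Burger \cite{Bu}.

\subsection{Definitions and notation.}

Let $G=PSL(2,\R)$, let $M=\Gamma\backslash\mathbb H$ be a closed hyperbolic surface, and let $SM=\Gamma\backslash G$, with its invariant probability measure. The horocycle flow $h_t$ and the geodesic flow $g_t$ are the right translations by
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\diag(e^{t/2},e^{-t/2})$.

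Let $0=\lambda_0<\lambda_1\leq\dots$ be the eigenvalues of the Laplacian $\Delta$ of $M$, with multiplicities, and let $\phi_n$ be real orthonormal eigenfunctions. Write $\lambda_n=1/4+r_n^2$, with $r_n>0$ when $\lambda_n>1/4$. Let $H_n\subset L^2(SM)$ be the irreducible representation generated by $\phi_n$. It is closed under complex conjugation.

We use the following result \cite[Theorem~1.2, Corollary~1.3 and \S2.7]{BF}. For each $\lambda_n>1/4$ there are a horocycle-invariant distribution $D_n$ supported on $H_n$ and a bounded function $\beta_n\in H_n$, the time-one value of a cocycle, with the following property. Let $f$ be a real function in the Sobolev space $W^\sigma(SM)$, $\sigma>11/2$, which belongs to $\bigoplus_{\lambda_n>1/4}H_n$. Then $\sum_n|D_n(f)|\,\|\beta_n\|_\infty<\infty$ and, uniformly on $SM$ as $T\to+\infty$,
\begin{equation}\label{eq:BF}
T^{-1/2}\Big(\int_0^Tf\circ h_t\,dt\Big)\circ g_{-\log T}
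=\sum_n2\re\big(D_n(f)T^{ir_n}\beta_n\big)+o(1).
\end{equation}
We call such an $f$ \emph{admissible} if the set $I(f)=\{n: D_n(f)\neq0\}$ is not empty. By \cite{FF} this excludes only coboundaries. Put
$$
\T_f=(\R/2\pi\Z)^{I(f)},\quad \theta(T)=(r_n\log T)_{n\in I(f)},\quad
B_\theta=\sum_{n\in I(f)}2\re\big(D_n(f)e^{i\theta_n}\beta_n\big).
$$
Let $\fM(T)$ and $P_\theta$ be the laws of $\int_0^Tf\circ h_t\,dt$ and of $B_\theta$, each divided by its $L^2$ norm. (The norm of $B_\theta$ is positive; see Lemma~\ref{lem:moments}.) The law $P_\theta$ depends continuously on $\theta\in\T_f$. By \eqref{eq:BF}, the L\'evy--Prohorov distance between $\fM(T)$ and $P_{\theta(T)}$ tends to zero.

A subset of the Teichm\"uller space $\mathcal T_g$ is \emph{negligible} if it is meagre and has Lebesgue measure zero. A set $A\subset(0,\infty)$ is \emph{sparse} if the outer measure of $(\log A)\cap[-t,t]$ is $o(t)$.

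\subsection{Limit distributions.}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $g\geq3$ there is a negligible set $\mathcal N_g\subset\mathcal T_g$ such that the following holds for every $M\notin\mathcal N_g$ and every admissible function on $SM$.
\begin{enumerate}
\item The laws $\fM(T)$ have no limit as $T\to+\infty$. In fact, any subset of $[1,\infty)$ along which they converge is sparse.
\item Let $T_j\to+\infty$. The sequence $\fM(TT_j)$ converges for all $T\in(0,1]$ if and only if $\theta(T_j)$ converges in $\T_f$. If $\theta(T_j)$ diverges, the set of all $T>0$ for which $\fM(TT_j)$ converges is sparse.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:types}
Under the same hypotheses, there are no $a_T\in\R$ and $b_T>0$ such that $(\int_0^Tf\circ h_t\,dt-a_T)/b_T$ converges in distribution to a non-degenerate law.
\end{corollary}

Neither the exceptional set nor the restriction on the genus can be removed from Theorem~\ref{thm:main}.

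\begin{theorem}\label{thm:symmetry}
Suppose that $M$ has a non-trivial orientation-preserving isometry, as every surface of genus $2$ does. Then there are a smooth admissible function and a sequence $T_j\to+\infty$ such that $\fM(TT_j)$ converges for all $T>0$, while $\theta(T_j)$ diverges.
\end{theorem}

\subsection{Non-resonant surfaces.}

The exceptional set is defined by a spectral condition.

\begin{definition}
A surface $M$ is \emph{non-resonant} if the numbers $r_n$, $n\geq1$, are linearly independent over $\Q$ and $\int_M\phi_n^3\neq0$ for all $n\geq1$.
\end{definition}

We prove that the conclusions of Theorem~\ref{thm:main} hold on every non-resonant surface. Theorem~\ref{thm:main} then follows from the next result.

\begin{theorem}\label{thm:typical}
For $g\geq3$, all surfaces outside a negligible subset of $\mathcal T_g$ are non-resonant.
\end{theorem}

\subsection{Organization of the paper.}

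In Section~\ref{sec:moments} we compute moments of the cocycles and derive the results on limit distributions. In Section~\ref{sec:degeneration} we reduce Theorem~\ref{thm:typical} to two propositions on degenerating surfaces. The first, proved in Section~\ref{sec:above}, carries any persistent resonance to the bottom of the spectrum. The second, proved in Section~\ref{sec:bottom}, shows that there is no resonance there. Section~\ref{sec:technical} contains the proofs of two estimates on collars.

\section{Moments of Cocycles and Limit Distributions.}\label{sec:moments}

\subsection{Second and third moments.}

The non-vanishing of the second moment below is \cite[Lemma~5.2]{BF}; we include a short proof.

\begin{lemma}\label{lem:moments}
Let $\lambda_n>1/4$. Then $0<|\int\beta_n^2|<\int|\beta_n|^2$. If $\int_M\phi_n^3\neq0$, then $\int\beta_n^3\neq0$.
\end{lemma}

\begin{proof}
Put $r=r_n$ and $s=1/2+ir$. Let $G$ act on $L^2(\R)$ by $v\mapsto|(g^{-1})'|^s\,v\circ g^{-1}$, and let $\iota:L^2(\R)\to H_n$ be a unitary equivalence. Take $v\in C_c^\infty(\R)$ with integral $1$, and set $v_T(x)=\int_0^Tv(Tx-t)\,dt$. These are smooth vectors, and
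\begin{equation}\label{eq:model}
T^{-1/2}\Big(\int_0^T\iota(v)\circ h_t\,dt\Big)\circ g_{-\log T}=T^{ir}\iota(v_T).
\end{equation}
For $T\geq 1$ the functions $v_T$ are uniformly bounded and supported in a fixed interval. They converge almost everywhere to the indicator function $\chi$ of $[0,1]$. By \eqref{eq:BF}, applied to the real and imaginary parts of $\iota(v)$, there are constants $c,c'$ such that $\iota(v_T)=c\beta_n+c'T^{-2ir}\bar\beta_n+o(1)$ uniformly. Hence $\iota(\chi)=c\beta_n$, with $c\neq0$, and $\iota(v_T)\to\iota(\chi)$ uniformly.

The bilinear form $\int\iota(v)\iota(v')$ is symmetric, non-zero, of norm at most $1$, and invariant under translations and dilations. So it equals $m_0\int\hat v(\xi)\hat v'(-\xi)|\xi|^{-2ir}d\xi$, where $0<|m_0|\leq1$ and the Fourier transform is unitary. The strict upper bound follows because $|\xi|^{-2ir}$ is not constant. The lower bound follows from
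$$
\int\iota(\chi)^2=\frac{2m_0}\pi\int_0^\infty\frac{1-\cos\xi}{\xi^{2+2ir}}\,d\xi
=\frac{2im_0}\pi\,\Gamma(-1-2ir)\sinh\pi r\neq0 .
$$

On the smooth vectors of $H_n$, the continuous $G$-invariant trilinear forms which are symmetric in the first two variables form a space of dimension one \cite[\S2.4]{BR}. One such form is
$$
l(v_1,v_2,v_3)=\int_{\R^3}v_1(x_1)v_2(x_2)v_3(x_3)\prod_{i<j}|x_i-x_j|^{s-1}\,dx ,
$$
where the integral converges absolutely. Thus $\int\iota(v)^3=m_1\,l(v,v,v)$ for all smooth vectors $v$, and $m_1\neq0$ if $\int_M\phi_n^3\neq0$. Apply this to $v_T$ and pass to the limit:
$$
\int\iota(\chi)^3=m_1\int_{[0,1]^3}\prod_{i<j}|x_i-x_j|^{s-1}dx
=\frac{2m_1\,\Gamma(s)^2}{s(3s-1)\Gamma(2s)}\neq0 .\qedhere
$$
\end{proof}

\subsection{The skewness function.}

Let $M$ be non-resonant and let $f$ be admissible. Put $m_k(\theta)=\int B_\theta^k$. The third moment of $P_\theta$ is the continuous function $S=m_3/m_2^{3/2}$ on $\T_f$.

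\begin{lemma}\label{lem:skewness}
For every $c\in\R$ and every $\alpha\in\T_f\setminus\{0\}$, the closed sets $\{S(\theta)=c\}$ and $\{S(\theta+\alpha)=S(\theta)\}$ have Haar measure zero.
\end{lemma}

\begin{proof}
Fix $n\in I(f)$ and all coordinates except $\theta_n$, and put $z=e^{i\theta_n}$. By orthogonality and Lemma~\ref{lem:moments},
$$
m_2=pz^2+p_0+\bar pz^{-2},\qquad m_3=qz^3+\dots+\bar qz^{-3},
$$
where $p_0>2|p|>0$ and $q\neq0$. The numbers $p,q$ do not depend on the other coordinates. The function $m_2$ has four simple zeros in $\C\setminus\{0\}$, and $pz^2<0$ at each of them. They are exactly the points of $\C\setminus\{0\}$ at which the rational function $S^2=m_3^2/m_2^3$ has odd order. So $S^2$ is not constant in $z$, and the first assertion follows from Fubini's theorem.

If $e^{2i\alpha_n}\neq1$ for some $n$, then $S^2(\theta+\alpha)$ and $S^2(\theta)$ have different points of odd order. They therefore agree for only finitely many $z$. Otherwise $m_2(\theta+\alpha)=m_2(\theta)$ for all $\theta$, and $\alpha_n=\pi$ for some $n$. Then $m_3(\theta+\alpha)-m_3(\theta)$ has leading term $-2qz^3$. In both cases Fubini's theorem applies again.
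\end{proof}

\subsection{Proof of the main theorem for non-resonant surfaces (Theorem~\ref{thm:main} and Corollary~\ref{cor:types}).}

The frequencies are rationally independent. So the flow $\theta\mapsto\theta+\theta(e^t)$ is uniquely ergodic on $\T_f$.

Suppose that $\fM(T)\to P$ as $T\to+\infty$ in a set $A\subset[1,\infty)$. Then $\theta(T)$, $T\in A$, accumulates only on the closed set $\{\theta:P_\theta=P\}$. This set lies in a level set of $S$, so it has neighbourhoods of arbitrarily small measure. By unique ergodicity $A$ is sparse. This proves (1).

If $\theta(T_j)\to\theta$, then $\fM(TT_j)\to P_{\theta+\theta(T)}$ for all $T>0$. Suppose instead that $\theta(T_j)$ has two limit points $\theta\neq\theta'$. Whenever $\fM(TT_j)$ converges, we have $S(\theta+\theta(T))=S(\theta'+\theta(T))$. By Lemma~\ref{lem:skewness} with $\alpha=\theta'-\theta$, and by unique ergodicity, such $T$ form a sparse set. Since $(0,1]$ is not sparse, (2) follows.

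Finally, suppose that some other normalization gave a non-degenerate limit. By the convergence of types theorem, all limit points of $\fM(T)$ would be images of one law under increasing affine maps. They all have mean $0$ and variance $1$, so they would coincide. This contradicts (1). \qed

\subsection{Surfaces with symmetries (Theorem~\ref{thm:symmetry}).}

Let $\psi$ be an orientation-preserving isometry of order $p\geq2$. The functions with $\phi\circ\psi=e^{2\pi i/p}\phi$ form an infinite-dimensional space invariant under $\Delta$. It contains an eigenfunction $\phi$ with eigenvalue $1/4+r^2$, $r>0$. The lift of $\psi$ to $SM$ commutes with $G$, so it acts by the scalar $e^{2\pi i/p}$ on the representation generated by $\phi$.

Let $\iota$, $v$, $\chi$ be as in the proof of Lemma~\ref{lem:moments}, for this representation, and let $f=\re\iota(v)$. By \eqref{eq:model}, the function $f$ is admissible, all its frequencies equal $r$, and $B_{\theta(T)}=\re(T^{ir}\iota(\chi))$. For $T_j=\exp(2\pi j/(pr))$ we get $B_{\theta(TT_j)}=B_{\theta(T)}\circ\psi^j$. Hence $\fM(TT_j)\to P_{\theta(T)}$. But every coordinate of $\theta(T_j)$ equals $2\pi j/p$. \qed

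\section{Resonances and Degenerating Surfaces.}\label{sec:degeneration}

\subsection{Persistence of resonances.}

Let $m_1,\dots,m_p$ be non-zero integers. A \emph{resonance of type} $(m_1,\dots,m_p)$ is an orthonormal $p$-tuple of real non-constant eigenfunctions whose eigenvalues $\mu_j$ satisfy
\begin{equation}\label{eq:relation}
\prod_{\pm}\Big(\sum_j\pm m_j\sqrt{\mu_j-1/4}\Big)=0 .
\end{equation}
The product is over all choices of signs, so it is a polynomial in the $\mu_j$. A \emph{cubic resonance} is a real normalized eigenfunction with $\int_M\phi^3=0$. The \emph{height} of a resonance is the largest eigenvalue involved. There are countably many types. A multiple eigenvalue gives a resonance of type $(1,1)$.

\begin{lemma}\label{lem:selection}
Fix a type. If it is the cubic type, assume that the spectrum is simple outside a negligible set. Then either the surfaces with a resonance of this type form a negligible set, or there is a continuous function $\mu$ on $\mathcal T_g$ such that every $M$ has such a resonance of height $\mu(M)$.
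\end{lemma}

\begin{proof}
We work in Fenchel--Nielsen coordinates. Locally the metrics can be chosen to depend analytically on the coordinates. Along any segment the eigenvalues and eigenfunctions can be arranged in analytic branches; see \cite[Chapter~14]{Bs} and \cite[Chapter~VII]{Ka}.

Locally, the eigenvalues below a given level are the roots of a monic polynomial with analytic coefficients. So, outside a negligible set, each eigenvalue is analytic and has locally constant multiplicity. Each simple eigenvalue has an analytic eigenfunction. The left side of \eqref{eq:relation}, or the integral $\int\phi_n^3$, thus defines countably many analytic functions on connected open sets. We remove the zero sets of those which are not identically zero. There remains a set $\Omega$ with negligible complement, such that any resonance at a point of $\Omega$ persists nearby. By analyticity it persists along the whole of every segment issuing from that point.

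Suppose that some point of $\Omega$ has a resonance. Then all of them do. For $M\in\Omega$ let $\mu(M)$ be the least height of a resonance. The logarithmic derivatives of positive eigenvalue branches are uniformly bounded on compact sets. Hence $\log\mu$ is Lipschitz on the intersection of $\Omega$ with any compact convex set, and $\mu$ extends continuously to $\mathcal T_g$. By elliptic regularity, resonances of bounded height pass to the limit.
\end{proof}

\subsection{A family of surfaces.}

Let $g\geq3$. Consider the graph with vertex set $\Z/(2g-2)\Z$, with the \emph{cycle edges} $e_v=\{v,v+1\}$ and the \emph{chords} $\{v,v+g-1\}$. It is trivalent and has no loops or multiple edges. Let $E$ be its set of edges. We write $h,\bar h$ for the two halves of an edge. Give $e_v$ the colour $1$ if $v$ is odd and $2$ if $v$ is even, and give the chords the colour $3$.

Glue pairs of pants according to this graph, with lengths $\ell_e$ and twists $\tau_e$. Twists are measured as fractions of the length. We fix them once and for all: $\tau_e=0$ for the colours $1$ and $3$, and any two distinct edges of colour $2$ have twists $\tau',\tau''$ such that
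\begin{equation}\label{eq:twist}
\cos2\pi N\tau'\,\sin2\pi N'\tau''\neq\pm\cos2\pi N\tau''\,\sin2\pi N'\tau'
\quad\text{for all } N,N'\geq1 .
\end{equation}
Almost every choice satisfies this condition. Call the resulting surface $M_\ell$. We allow $\ell_e=0$, which gives a pair of cusps. The surface $M_0$ is a union of copies $P_v$ of $P=\Gamma(2)\backslash\mathbb H$, whose cusps are labelled by the colours.

Put $H_e=\pi/\ell_e$. For small $\ell_e$ the collar of $e$ has coordinates $x\in\R/\Z$ and $1\leq y\leq H_e-1$, in which the metric is
$$
\rho_\ell(y)(dx^2+dy^2),\qquad\rho_\ell(y)=\ell_e^2/\sin^2(\ell_ey).
$$
Each half-edge has such coordinates, with $x=0$ on a seam. The two systems are related by $(x,y)\mapsto(\tau_e-x,H_e-y)$. For $\ell_e=0$ they become the usual cusp coordinates. The reflection of $P$ in its seams is given by $x\mapsto-x$ in every cusp; the words \emph{even} and \emph{odd}, for functions on $P$, refer to it.

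The seams of a pair of pants lift to three geodesics whose Gram matrix has the off-diagonal entries $-\cosh(\ell_e/2)$. Hence the complement of the collars can be identified with a fixed compact surface on which the metric depends analytically on the $\ell_e^2$, up to and including $\ell_e=0$. The identification can be chosen to respect $(x,y)$ near $y=1$.

\subsection{Proof that typical surfaces are non-resonant (Theorem~\ref{thm:typical}).}

The following two propositions are proved in Sections~\ref{sec:above} and~\ref{sec:bottom}.

\begin{proposition}\label{prop:above}
Let $\mu$ be a continuous function on $(0,\infty)^E$ such that $\mu(\ell)$ is an eigenvalue of $M_\ell$ for all $\ell$. Then $\mu(\ell)$ has a limit as $\ell\to0$, and the limit is at most $1/4$.
\end{proposition}

\begin{proposition}\label{prop:bottom}
There is a curve $\ell_e=e^{-c_eL}$, with all $c_e\geq1$, which has the following property. Let $\mu(L)$ be a continuous choice of eigenvalue along the curve, with limit at most $1/4$ as $L\to+\infty$, and fix a type. Then for large $L$ there is no resonance of this type with height at most $\mu(L)$.
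\end{proposition}

Together they exclude the second alternative in Lemma~\ref{lem:selection}. We apply this first to all types $(m_1,\dots,m_p)$. This gives the independence of the $r_n$, and in particular the simplicity of the spectrum, outside a negligible set. We can then apply it to the cubic type. \qed

\subsection{Boundary value problems.}\label{ss:bvp}

Let $E'\subset E$, and fix the lengths of the other edges. Let $X$ be the surface with $\ell_e=0$ for $e\in E'$, and let $Y$ be $X$ with the cusps $\{y>1\}$ removed. Write $\lambda=s(1-s)$.

For $n\neq0$ and $k=2\pi|n|$, the equation $U''=(k^2-\lambda y^{-2})U$ has solutions $K_n^\pm$, holomorphic in $\lambda$, such that
\begin{equation}\label{eq:Bessel}
(K_n^\pm,\ k^{-1}\partial_yK_n^\pm)=e^{\pm k(y-1)}\big((1,\pm1)+O(1/|ky|)\big)
\end{equation}
for $|y|\geq1$ and $-\pi/2\leq\arg y\leq\pi/4$. This is Hankel's expansion of Bessel functions \cite[Chapter~7]{Ol}. For $s\neq1/2$ put $K_0^-=y^{1-s}$ and $K_0^+=y^s$.

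For $u\in H^2(Y)$ we define $a_{h,n}(u)$ and $b_{h,n}(u)$ as follows: on the boundary circle of the half-edge $h$, the function $u$ has the Cauchy data of
$$
\sum_n\big(a_{h,n}K_n^-(y)+b_{h,n}K_n^+(y)\big)e^{2\pi inx}.
$$
We regard $a(u)$ and $b(u)$ as the Fourier coefficients of elements of $H^{3/2}(\partial Y)$. Let
$$
\cP_0(s):H^2(Y)\to L^2(Y)\oplus H^{3/2}(\partial Y),\qquad \cP_0(s)u=\big((\Delta-\lambda)u,\,b(u)\big).
$$
This is an elliptic problem of index zero. Its inverse is given by the meromorphic continuation of the resolvent of $X$. The Eisenstein series are the solutions of $\Delta u=\lambda u$ with $b_{h,n}=0$ for $n\neq0$. They satisfy $(a_{h,0})=\Phi(s)(b_{h,0})$, where $\Phi$ is the scattering matrix.

Let $s_*=1/2+ir_*$ with $r_*>0$, and let $\lambda_*=s_*(1-s_*)$. We use the following standard facts \cite{He}, \cite{Iw}. The matrix $\Phi$ is holomorphic and unitary at $s_*$. The kernel of $\cP_0(s_*)$ is the space $\cE$ of cusp forms with eigenvalue $\lambda_*$. The polar part of the resolvent is $(\lambda_*-\lambda)^{-1}$ times the orthogonal projection on $\cE$. By Green's formula it follows that $\cP_0(s)^{-1}-(\lambda_*-\lambda)^{-1}\Pi$ is holomorphic at $s_*$, where
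\begin{equation}\label{eq:polar}
\Pi(f,b)=\sum_j\Big(\int_Yf\psi_j+\sum_h\sum_{n\neq0}4\pi|n|\,b_{h,n}\,a_{h,-n}(\psi_j)\Big)\psi_j
\end{equation}
and $(\psi_j)$ is a real orthonormal basis of $\cE\subset L^2(X)$.

Given a $2\times2$ matrix $C(s)$ and $\zeta,w\in\C^{E'}$ with $|w_e|<1$, put
$$
\cP(s,\zeta,w)u=\big((\Delta-\lambda)u,\ b(u)-\mathcal Ga(u)\big),
$$
where, for an edge $e$ with halves $h,\bar h$ and for $n\neq0$,
$$
(\mathcal Ga)_{h,n}=w_e^{|n|}e^{-2\pi in\tau_e}a_{\bar h,-n},\qquad
\binom{(\mathcal Ga)_{h,0}}{(\mathcal Ga)_{\bar h,0}}=\zeta_eC(s)\binom{a_{h,0}}{a_{\bar h,0}}.
$$
The next lemma, proved in \S\ref{ss:gluing}, says that this is a model for opening the cusps. It is essential that complex lengths are allowed.

\begin{lemma}\label{lem:gluing}
There is a matrix $C(s)$, holomorphic near $s_*$ and unitary at $s_*$, with the following property. For $e\in E'$ let $\ell_e$ be a small complex number with $-\pi/4<\arg\ell_e<\pi/2$ and $\re H_e>2$, and put
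$$
\zeta_e=\ell_e^{2s-1},\qquad w_e=e^{-2\pi(H_e-2)}.
$$
We also allow $\ell_e=\zeta_e=w_e=0$. For $s$ near $s_*$, and as long as the $\zeta_e$ stay bounded, there is an operator
$$
\cP_\ell(s)=\cP(s,\zeta,w)+O\big(\max\nolimits_{e\in E'}|\ell_e|\big),
$$
holomorphic in $s$ and in the non-zero $\ell_e$. For real $\ell$, its kernel consists of the restrictions to $Y$ of the solutions of $\Delta u=\lambda u$ on $M_\ell$ which have $b=0$ in the cusps of $M_\ell$.

The description of the modes $n\neq0$ is valid for $s$ in any bounded set. For real $\ell$ these modes are $O\big((|a_{h,n}|+|a_{\bar h,-n}|)e^{-2\pi|n|(y-1)}\big)$ on $1\leq y\leq H_e/2$.
\end{lemma}

\section{Eigenvalues above One Quarter.}\label{sec:above}

In this section we prove Proposition~\ref{prop:above}. A limit above $1/4$ would produce cusp forms on all nearby surfaces with pinched chords. By analytic continuation we transfer these forms to the model $\cP(s,0,w)$. We then show that the model does not have them.

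\subsection{Limits of eigenvalues.}

Let $\mu$ be as in Proposition~\ref{prop:above}. The following lemma is proved in \S\ref{ss:variation}.

\begin{lemma}\label{lem:variation}
Near $\ell=0$ the function $\mu$ is bounded and, for some constant $C$, the function $\mu(\ell)+C\sum_e\ell_e^2$ is non-decreasing in each variable.
\end{lemma}

In particular $\mu$ has a limit when some or all of the lengths tend to zero, the others being small and fixed.

\begin{lemma}\label{lem:limit}
Let $\ell_e=t\to0$ for $e\in E'$, and suppose that $\mu\to\lambda_*>1/4$. Then $X$ has a cusp form with eigenvalue $\lambda_*$, and $\mu-\lambda_*=O(t)$ along some sequence $t\to0$.
\end{lemma}

\begin{proof}
Cusp forms have no constant terms. Therefore
\begin{equation}\label{eq:factor}
\cP(s,\zeta,0)=(I-\mathcal K)\cP_0(s),\qquad\det(I-\mathcal K)=\det(I-\zeta C\Phi),
\end{equation}
where $\mathcal K$ has finite rank and is holomorphic at $s_*$. Here $\zeta C$ has the blocks $\zeta_eC(s)$. Choose a number $\zeta_*$ of modulus one such that the determinant is non-zero at $s_*$ when all $\zeta_e=\zeta_*$.

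Write $\mu=s(1-s)$ with $s=1/2+ir(t)$. The function $r(t)\log t$ is continuous and tends to $-\infty$. So $t^{2s-1}=\zeta_*$ along a sequence $t\to0$. Along this sequence $\cP(s,\zeta_*,0)$ is within $O(t)$ of a non-invertible operator, by Lemma~\ref{lem:gluing}. Hence $\cP_0^{-1}$ has a pole at $s_*$. The pole is simple, so $s-s_*=O(t)$.
\end{proof}

For the rest of the section we assume, for contradiction, that $\lambda_*=\lim_{\ell\to0}\mu(\ell)>1/4$. Lemma~\ref{lem:limit} with $E'=E$ and Lemma~\ref{lem:variation} give a sequence $t_j\to0$ such that $\mu=\lambda_*+O(t_j)$ on all of $(0,t_j]^E$. Now pinch the chords and apply Lemma~\ref{lem:limit} again. We obtain:

\smallskip
\noindent$(*)$\quad\emph{If the chords have length $0$ and the cycle edges have any lengths in $(0,t_j]$, then $M_\ell$ has a cusp form with eigenvalue $\lambda_*+O(t_j)$.}

\subsection{Continuation to complex lengths.}

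From now on $E'=E$, and $\ell_e=\zeta_e=w_e=0$ on the chords. We call an element of the kernel of $\cP$ or $\cP_\ell$ \emph{cuspidal} if it is non-zero and has mean zero on every boundary circle of colour $3$.

For real lengths, $w_e$ is far smaller than the error in Lemma~\ref{lem:gluing}. We reverse this by turning the lengths towards the imaginary axis.

\begin{lemma}\label{lem:transfer}
There is a Weierstrass polynomial $W(s,w)$ at $(s_*,0)$, of positive degree in $s$, such that $\cP(s,0,w)$ has a cuspidal solution at every zero of $W$ near $(s_*,0)$.
\end{lemma}

\begin{proof}
\emph{Reduction to finite dimension.} Let $\zeta_e=\zeta$ on all cycle edges. Let $\mathcal O$ be the set of $\zeta\in\C$ for which the determinant in \eqref{eq:factor} is non-zero at $s_*$. Its complement is finite. It contains the open unit disc, since $C$ and $\Phi$ are unitary. By \eqref{eq:polar} and \eqref{eq:factor}, all the operators $\cP(s_*,\zeta,0)$, $\zeta\in\mathcal O$, have kernel $\cE$ and range $\ker\Pi$.

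Fix a projection $\pi_0$ onto this range. For an operator $\mathcal Q$ near one of these operators and for $\psi\in\cE$, let $J\psi$ be the unique element of $\psi+\cE^\perp$ with $\pi_0\mathcal QJ\psi=0$. Put $A(\mathcal Q)=\Pi\mathcal QJ$. Let $Z(\mathcal Q)\psi$ be the vector of means of $J\psi$ on the circles of colour $3$. The matrices $A$ and $Z$ are holomorphic in $\mathcal Q$, and $\ker\mathcal Q=J\ker A$. Since $\Pi$ ignores the zero modes of $b$,
\begin{equation}\label{eq:A}
A(\cP(s,\zeta,w))=(\lambda_*-\lambda)I+O(|s-s_*|^2+|w|),
\end{equation}
locally uniformly in $\zeta\in\mathcal O$. A cuspidal solution exists exactly when all maximal minors of $\binom AZ$ vanish. Let $F(\mathcal Q)$ be any linear combination of these minors.

\emph{A vanishing resultant.} Fix $\zeta_*\in\mathcal O$ of modulus one. For large $j$ choose $t<t_j$, comparable to $t_j$, with $t^{2s_*-1}=\zeta_*$. Put $L=\log(1/t)$. Move the lengths of the cycle edges along the following path. First let all of them equal $te^{i\varphi}$, where $\varphi$ increases from $0$ until $|w_e|=L^{-3}$. Then add to each $H_e$ an imaginary number of modulus at most $1$. In this way $w$ reaches any given point of the torus $\{|w_e|=L^{-3}\}$. At the end of the path,
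\begin{equation}\label{eq:end}
\ell_e=it\,(1+O(t\log L)).
\end{equation}

Along the path, and for $|s-s_*|\leq2L^{-2}$, the numbers $\ell_e^{2s-1}$ are within $O(1/L)$ of the segment $[0,\zeta_*]\subset\mathcal O$, and within $O(t\log L)$ of each other. By Lemma~\ref{lem:gluing}, \eqref{eq:A} and Rouch\'e's theorem, $\det A(\cP_\ell(s))$ has exactly $\dim\cE$ zeros $s_i$ in the disc $|s-s_*|<L^{-2}$. The product
$$
R(\ell)=\prod_iF(\cP_\ell(s_i))
$$
is a polynomial in the integrals $\oint F^k\,d\log\det A$ over the boundary of this disc. So it is holomorphic near the path. By $(*)$ it vanishes for all real $\ell$ near the starting point. Hence it vanishes along the whole path.

\emph{Passage to the model.} Let $\hat R(\zeta,\Lambda,w)$ be the same product for the family
$$
s\mapsto\cP\big(s,\zeta e^{-2\Lambda(s-s_*)},w\big),
$$
taken over the zeros which tend to $s_*$ as $w\to0$. Differentiate the contour integrals in $w$ at $w=0$. By \eqref{eq:A}, the results are residues at $s_*$. It follows that every Taylor coefficient $\hat R_\nu(\zeta,\Lambda)$ of $\hat R$ at $w=0$ is a polynomial in $\Lambda$, with coefficients holomorphic in $\zeta\in\mathcal O$.

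Take $\zeta=e^{-\pi r_*}\zeta_*$ and $\Lambda=L-i\pi/2$. Then $\zeta e^{-2\Lambda(s-s_*)}=(it)^{2s-1}$, and $\hat R$ is holomorphic on the polydisc $\{|w_e|\leq L^{-3}\}$. On the torus $\{|w_e|=L^{-3}\}$ compare the contour integrals for $\hat R$ and for $R=0$. By \eqref{eq:end} and Lemma~\ref{lem:gluing} we get $\hat R=O(e^{-L}L^{C})$ there. Cauchy's inequalities give
$$
\hat R_\nu(e^{-\pi r_*}\zeta_*,\,L-i\pi/2)=O(e^{-L}L^{C_\nu})
$$
along a sequence $L\to\infty$. So this polynomial in $\Lambda$ is zero. This holds for all but finitely many $\zeta_*$ on the unit circle. Therefore $\hat R_\nu\equiv0$, and in particular $\hat R(0,0,w)\equiv0$.

Thus $F(\cP(s,0,w))$ is divisible by one of the irreducible factors of the germ $\det A(\cP(s,0,w))$. A complex vector space is not a finite union of proper subspaces. So a single factor $W$ divides all the functions $F$.
\end{proof}

\subsection{Two pairs of pants.}

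The multiplicity of $\lambda_*$ on $P$ is unknown. Gluing two copies of $P$ reduces it to at most two. Let $\mathcal Q_t(s)$ be the operator $\cP(s,0,w)$ on two copies of $P$ joined by an edge of colour $1$, with $w_e=t$ on that edge and $b=0$ on the other circles.

\begin{lemma}\label{lem:split}
For small $t$, the values of $s$ near $s_*$ at which $\mathcal Q_t(s)$ is not invertible are given by finitely many non-constant holomorphic functions $s_i(t)$, with $s_i(0)=s_*$. For small $t\neq0$ the inverse has a simple pole at each $s_i(t)$. The kernel there is spanned by at most one even and at most one odd function, each of the form $(u,\pm u)$.
\end{lemma}

\begin{proof}
The twist is zero, so $\mathcal Q_t$ commutes with the reflection and with the exchange of the two copies. Each of the four symmetry classes gives a problem on one copy of $P$, for functions of a given parity. The condition is $b_n=\epsilon t^na_n$, $n\geq1$, on the cosine or sine coefficients at the cusp $1$, all other coefficients $b$ being zero. For each parity both signs $\epsilon=\pm1$ occur.

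Let $\psi_1,\dots,\psi_d$ be a real orthonormal basis of the cusp forms on $P$ of this parity with eigenvalue $\lambda_*$. The vectors $\alpha_n=(a_n(\psi_j))_j$ span $\R^d$. Let $n_i$ be the least $n$ such that $\alpha_1,\dots,\alpha_n$ have rank $i$. Let $G(s)$ be the matrix of the map $(b_n)\mapsto(a_n)$ induced by $\cP_0(s)^{-1}$. By \eqref{eq:polar}, for some constant $c\neq0$,
$$
G_{nm}(s)=\frac{c\,m\,\langle\alpha_n,\alpha_m\rangle}{\lambda-\lambda_*}+\text{a holomorphic function}.
$$
For $s\neq s_*$ the problem is invertible unless the Fredholm determinant
$$
\det\big(I-\epsilon\diag(t^n)G\big)=\sum_{I\text{ finite}}(-\epsilon)^{|I|}\,t^{\sum_{n\in I}n}\det(G_{nm})_{n,m\in I}
$$
vanishes. The minor indexed by $I$ has a pole of order at most the rank of $(\alpha_n)_{n\in I}$. So the power $(\lambda-\lambda_*)^{-i}$, $1\leq i\leq d$, first occurs in degree $n_1+\dots+n_i$ in $t$. In that degree only $I=\{n_1,\dots,n_i\}$ contributes. Its coefficient is a non-zero multiple of the Gram determinant of real independent vectors, so it is not zero.

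The Newton polygon of $(\lambda-\lambda_*)^d$ times the determinant therefore has $d$ sides of width one, with the distinct slopes $n_i$. Its $d$ roots are holomorphic in $t$ and satisfy
$$
\lambda-\lambda_*=\epsilon\,\gamma_it^{n_i}(1+O(t)),
$$
where $\gamma_i\neq0$ does not depend on $\epsilon$. They account for the full multiplicity $d$ at $t=0$, so $s_*$ is not a singular value for $t\neq0$. For small $t\neq0$ the $2d$ roots of a given parity are simple and distinct. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:above}.}

Let $\mathsf E$ be the Eisenstein series of the cusp $3$ of $P$. It is even. For $n\neq0$, its coefficient $a_{2,n}(\mathsf E)$ at the cusp $2$ is a non-zero meromorphic factor times $\sum_{q\text{ odd}}c_q(n)q^{-2s}$, where $c_q$ is the Ramanujan sum \cite[Chapter~3]{Iw}. So it does not vanish identically in $s$. Let $u$ be a solution of $\Delta u=\lambda u$ on the truncation of $P$ such that $b(u)$ is supported on the non-zero modes of the cusp $2$. Green's formula gives
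\begin{equation}\label{eq:Green}
(2s-1)\,a_{3,0}(u)=\sum_{n\neq0}4\pi|n|\,b_{2,n}(u)\,a_{2,-n}(\mathsf E).
\end{equation}

Let $W$ be as in Lemma~\ref{lem:transfer}, and first put $w_e=0$ on the edges of colour $2$. The problem splits into pairs of pants joined by edges $e$ of colour $1$. So every root of $W$ is one of the numbers $s_i(w_e)$. The product of the holomorphic functions $W(s_i(w_e),w)$ vanishes identically, hence so does one of them. After relabelling, we may suppose that it has $e=e_1$. Fix a small $t\neq0$ such that $s_1=s_i(t)$ differs from $s_*$ and is not a zero of any $a_{2,n}(\mathsf E)$, $n\neq0$. Then $\cP_0(s_1)$ is invertible.

Now put $w_{e_1}=t$, $w_{e_0}=w_{e_2}=\varepsilon$, and $w_e=0$ on all other edges. Let $\varepsilon\to0$. By continuity of the roots of $W$, there are cuspidal solutions $u$ with $s\to s_1$. They vanish outside the four distinct pairs of pants $P_0,P_1,P_2,P_3$.

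Let $u'$ be the restriction of $u$ to $P_1\cup P_2$, and let $b$ be the part of $b(u)$ on $P_0\cup P_3$. The gluing condition reads $b=\mathcal G_\varepsilon u'$, where $\|\mathcal G_\varepsilon\|=O(\varepsilon)$. On $P_0\cup P_3$ we have $u=O(\|b\|)$. Hence $\mathcal Q_t(s)u'=O(\varepsilon\|b\|)$. Since the pole of $\mathcal Q_t^{-1}$ is simple, there is $\psi\in\ker\mathcal Q_t(s_1)$ such that
\begin{equation}\label{eq:probe}
u'=\psi+O(\varepsilon\|b\|),\qquad b=\mathcal G_\varepsilon\psi+O(\varepsilon^2\|b\|).
\end{equation}

Each basis function of this kernel has a non-zero mode $n\neq0$ at the cusp $2$. Otherwise, by analytic continuation, its lift to $\mathbb H$ would be a non-zero multiple of $y^{1-s_1}$, which is not invariant. Let $N$ and $N'$ be the first such modes of the even and of the odd basis function. Let $\tau',\tau''$ be the twists of $e_0,e_2$. Up to non-zero constants, the images of these functions under $\mathcal G_\varepsilon$ are $\varepsilon^N(V+o(1))$ and $\varepsilon^{N'}(V'+o(1))$, where
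\begin{align*}
V&=\big(\cos2\pi N(\tau'-x),\ \pm\cos2\pi N(\tau''-x)\big),\\
V'&=\big(\sin2\pi N'(\tau'-x),\ \pm\sin2\pi N'(\tau''-x)\big).
\end{align*}
If one parity is absent, we omit the corresponding vector. The vectors $V,V'$ are linearly independent. So by \eqref{eq:probe}, $b=0$ would force $u=0$. Moreover $b/\|b\|$ converges along a subsequence to $\xi V+\xi'V'$, with $(\xi,\xi')\neq(0,0)$.

Since $u$ is cuspidal, the left side of \eqref{eq:Green} vanishes on $P_0$ and on $P_3$. In the limit we get
\begin{align*}
\xi\kappa_N\cos2\pi N\tau'+\xi'\kappa_{N'}\sin2\pi N'\tau'&=0,\\
\xi\kappa_N\cos2\pi N\tau''\pm\xi'\kappa_{N'}\sin2\pi N'\tau''&=0,
\end{align*}
where $\kappa_n=n\,a_{2,n}(\mathsf E)\neq0$. This contradicts \eqref{eq:twist}. \qed

\section{The Bottom of the Spectrum.}\label{sec:bottom}

In this section we prove Proposition~\ref{prop:bottom}. We take $c_e\in[1,11/10]$, with irrational ratios, such that $c_{e_1}<\dots<c_{e_{2g-3}}$ and all the other $c_e$ are larger. One more condition, satisfied by almost all $c$, is imposed in \S\ref{ss:relations}. Put $\delta=e^{-L}$ and $z=1/L$.

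By a theorem of Otal and Rosas \cite{OR}, $\lambda_{2g-2}>1/4$ on every closed surface of genus $g$, and $P$ has no eigenvalue in $(0,1/4]$. We treat separately the eigenvalues $\lambda_1,\dots,\lambda_{2g-3}$ and those just above $1/4$.

\subsection{Small eigenvalues.}

\begin{lemma}\label{lem:small}
As $L\to\infty$ we have $\lambda_{2g-3}\to0$, and $\lambda_j/\lambda_{j+1}\to0$ for $1\leq j<2g-3$. For large $L$, $\int\phi_j^3\neq0$ for $1\leq j\leq2g-3$.
\end{lemma}

\begin{proof}
For a vector $\psi=(\psi_v)$, let $\tilde\psi$ be the function equal to $\psi_v$ on the component $Y_v$ of $Y$ and linear in $y$ on the collars. These test functions show that $\lambda_{2g-3}=O(\delta)$.

Let $\phi=\phi_j$ and $\lambda=\lambda_j$, $j\leq2g-3$, and let $\psi_v$ be the mean of $\phi$ on $Y_v$. By the Poincar\'e inequality and interior estimates on a slightly larger region, $\phi=\psi_v+O(\delta^{1/2})$ on $Y_v$. On a collar $\tilde\psi$ is harmonic. The solution of $\Delta u=1$ with zero boundary values is $\log(\sin\ell_ey/\sin\ell_e)=O(L)$. The maximum principle therefore gives
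$\|\phi-\tilde\psi\|_\infty\leq C\delta^{1/2}+CL\lambda\|\phi\|_\infty$,
so that $\phi=\tilde\psi+O(\delta^{1/2})$ everywhere. It follows that
$$
\int\phi^3=2\pi\sum_v\psi_v^3+O(\delta^{1/2}),
$$
and the same approximation holds for inner products. Pair the equation $\Delta\phi=\lambda\phi$ with the test function of a coordinate vector. This gives
$$
\sum_{e=\{v,v'\}}\ell_e(\psi_v-\psi_{v'})=2\pi^2\lambda\,\psi_v+O(\delta^{3/2}).
$$

The left side is a weighted graph Laplacian, in which each weight $\ell_{e_i}$ dominates all later ones. On unit vectors with $\psi_1=\dots=\psi_i$ its quadratic form is $\ell_{e_i}((\psi_i-\psi_{i+1})^2+o(1))$. Hence its non-zero eigenvalues are asymptotic to $(1+1/i)\ell_{e_i}$, $1\leq i\leq2g-3$. Its eigenvectors tend to multiples of $(1,\dots,1,-i,0,\dots,0)$, with $i$ entries equal to $1$. The gaps in its spectrum are at least a constant times $\delta^{11/10}$. So $\psi$ is within $O(\delta^{2/5})$ of an eigenvector, and $2\pi^2\lambda$ is within $O(\delta^{3/2})$ of its eigenvalue. By orthogonality, distinct $j$ give distinct eigenvectors. This proves the first assertion.

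For $i\geq2$ the second assertion follows from $i-i^3\neq0$. For $i=1$, let $\chi\to(1,-1,0,\dots,0)$ be the eigenvector, and put $t=\ell_{e_2}/\ell_{e_1}\geq\delta^{1/10}$. The equations at the vertices $v\geq3$ give $\chi_3=t/2+o(t)$ and $\chi_v=o(t)$ for $v\geq4$. Since $\sum\chi_v=0$, we get $\chi_1+\chi_2=-t/2+o(t)$. Thus $\sum\chi_v^3=-3t/2+o(t)$, which dominates the error $O(\delta^{2/5})$.
\end{proof}

\subsection{Eigenvalues near one quarter.}

Let $\lambda=1/4+r^2$ with $r$ small. For a half-edge $h$, let $u_{h,0}(y)$ be the zero mode of $u$. Let $v_h$ and $p_h$ be the value and the derivative of $y^{-1/2}u_{h,0}$ at $y=1$. We derive two relations between the vectors $v$ and $p$.

\emph{The pants.} The diagonal and off-diagonal entries of the scattering matrix of $P$ are \cite[Chapter~11]{He}
$$
\varphi(s)\frac{2^{1-2s}}{2^{2s}-1}\quad\text{and}\quad\varphi(s)\frac{1-2^{1-2s}}{2^{2s}-1},
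$$
where $\varphi$ is the scattering coefficient of the modular group, and $\varphi(1/2)=-1$. Thus $\Phi(1/2)=-I$. So the Eisenstein series vanish at $s=1/2$, and their derivatives in $s$ are eigenfunctions realizing every vector $p$.

Consider a solution at $\lambda=1/4$ with $p=0$ and with $b_{h,n}=0$ for $n\neq0$. Green's formula with these derivatives gives $v=0$. The solution is then a cusp form, hence zero. So the problem in which $p$ and the $b_{h,n}$, $n\neq0$, are prescribed is invertible at $\lambda=1/4$. By Lemma~\ref{lem:gluing} for the modes $n\neq0$, an eigenfunction of $M_\ell$ is determined by $p$, is $O(|p|)$ on $Y$, and satisfies
$$
v=(N+O(\delta))p,\qquad N=\frac1{ir}(I+\Phi)(I-\Phi)^{-1}=N_1I+N_2J .
$$
Here $J_{hh'}=1$ if $h$ and $h'$ are distinct half-edges at the same vertex, which we write $h\sim h'$, and $J_{hh'}=0$ otherwise. The functions $N_1,N_2$ are holomorphic in $r^2$, and $N_2(0)=-\log2$.

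\emph{The collars.} In the variable $\eta=\ell_ey$ the zero mode solves $U''+\lambda U/\sin^2\eta=0$. Let $U_\pm$ be the solutions which are symmetric and antisymmetric about $\pi/2$. At $r=0$, the function $(\sin\eta)^{-1/2}U$ of the variable $\varsigma=\log\tan(\eta/2)$ solves $V''=V/(4\cosh^2\varsigma)$. By convexity, $U_+$ has no zeros, and both solutions have non-zero asymptotic slope in $\varsigma$. By the method of Frobenius we can therefore normalize so that, as $\eta\to0$,
$$
\eta^{-1/2}U_\pm=r^{-1}\sin(\vartheta_\pm(r)-r\log\eta)+O(\eta^{3/2}),
$$
and likewise for the derivative in $\log\eta$. The functions $\vartheta_\pm$ are odd and holomorphic. The number $\gamma=\vartheta_+'(0)-\vartheta_-'(0)$ is non-zero because $U_+$ and $U_-$ are independent.

Put $\omega=rL$. Let $\Xi$ be the matrix which acts on the vector $(1,\pm1)$, supported on the two halves of $e$, as multiplication by $c_e\omega+\vartheta_\pm(r)$. Write the zero mode in the collar of $e$ as
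\begin{equation}\label{eq:amplitude}
\ell_e^{-1/2}(A_e^+U_++A_e^-U_-),
\end{equation}
and let $A$ be the vector with components $A_e^+(1,1)+A_e^-(1,-1)$. Then $v=(r^{-1}\sin\Xi+O(\delta))A$ and $p=-(\cos\Xi+O(\delta))A$. Combining this with the relation from the pants, we obtain
\begin{equation}\label{eq:secular}
\big(\sin\Xi+r\cos\Xi\,N+O(r\delta)\big)p=0 .
\end{equation}
The matrix is holomorphic in $r$. The estimate holds for small real $r$, and for complex $r$ with $\omega$ bounded.

By \eqref{eq:secular}, an eigenvalue with small $r>0$ satisfies $\min_e|\sin c_e\omega|\leq Cr$. There are arbitrarily large $\omega$ with $\min_e|\sin c_e\omega|>1/2$, by almost periodicity, since this holds at $\omega=\pi/2$. The continuous function $L\sqrt{\max(\mu(L)-1/4,0)}$ cannot cross these values once $L$ is large. So it is bounded. Consequently every eigenvalue in $(1/4,\mu(L)]$ has
$$
\omega=\omega_0+O(z),\qquad\omega_0=\pi k/c_e,
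$$
for a unique edge $e$ and a bounded integer $k$. We have $k\geq1$, since for small $\omega$ the inequality $|\sin c_e\omega|\leq Cr=C\omega z$ is false.

Fix $e$ and $k$, and let $h,\bar h$ be the halves of $e$. Drop the error term in \eqref{eq:secular} and multiply by $(\cos\Xi)^{-1}$. The matrix becomes $D+rN_2J$, where $D=\tan\Xi+rN_1$. We eliminate the other edges. The inverse of their block is $\diag(\cot c_{h'}\omega)+O(r)$. Its term of order $r$ links only half-edges on a common edge or at a common vertex. The graph has no multiple edges, so the Schur complement is
\begin{equation}\label{eq:Schur}
D_e-r^2\diag(\Sigma_h,\Sigma_{\bar h})+O(r^4),\qquad
\Sigma_h=(\log2)^2\sum_{h'\sim h}\cot c_{h'}\omega+r\,\Sigma_h',
\end{equation}
where $\Sigma'_h$ is a polynomial in the same cotangents.

Substitute $\omega=\omega_0+z\upsilon$ and $r=z\omega$, and divide by $z$. At $z=0$ the resulting matrix has the eigenvalues $c_e\upsilon+\omega_0(\vartheta_\pm'(0)+N_1(0))$. As $\gamma\neq0$, its determinant has two simple roots $\upsilon$. They give two roots $\omega_{e,k,\pm}(z)$ and two kernel vectors, all holomorphic at $z=0$. At $z=0$ the kernel vectors are supported on $e$, where they equal $(1,\pm1)$. Restoring the error term changes the roots and the vectors by $O(\delta)$, and the roots remain simple. Thus orthogonal eigenfunctions with eigenvalues in $(1/4,\mu(L)]$ have distinct labels $(e,k,\pm)$.

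\subsection{Absence of relations.}\label{ss:relations}

Write \eqref{eq:Schur} in the basis $(1,\pm1)$. At $\omega=\omega_{e,k,\pm}$ we find
$$
\tan(c_e\omega+\vartheta_\pm)+rN_1
=\frac{r^2}2(\Sigma_h+\Sigma_{\bar h})\mp\frac{r^3}{4\gamma}(\Sigma_h-\Sigma_{\bar h})^2+O(r^4).
$$
Let $\omega^{(i)}_\pm$ be the coefficient of $z^i$ in $\omega_{e,k,\pm}$. For the four edges $e'$ adjacent to $e$ put $t_{e'}=\cot(\pi kc_{e'}/c_e)$. For $i\leq3$ the coefficients $\omega^{(i)}_\pm$ are polynomials in $1/c_e$, the $c_{e'}$ and the $t_{e'}$. Solving the equation order by order gives $\omega_+^{(1)}-\omega_-^{(1)}=-\omega_0\gamma/c_e$. Then, up to terms of lower degree in a given $t_{e'}$,
\begin{equation}\label{eq:poles}
\begin{aligned}
\omega_\pm^{(2)}&=\frac{\omega_0^2(\log2)^2}{2c_e}\,t_{e'}+\dots,\\
\omega_+^{(3)}-\omega_-^{(3)}&=\frac{\omega_0^3(\log2)^2}{2c_e}\Big(\frac{c_{e'}}{c_e}\gamma-\frac{(\log2)^2}\gamma\Big)t_{e'}^2+\dots
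\end{aligned}
\end{equation}
In the second formula the first summand comes from the derivative of $\cot c_{e'}\omega$, and the terms $\Sigma'$ cancel.

Let $m_{e,k,\pm}$ be integers, not all zero, with finite support. We claim that the coefficients of $z^2$ and $z^3$ in $\sum m_{e,k,\pm}\,\omega_{e,k,\pm}$ are not both identically zero as meromorphic functions of $c$.

Choose $(e,k)$ in the support with $k$ maximal, an adjacent edge $e'$, and a large prime $j$. Consider a generic point of the hyperplane $c_{e'}/c_e=j/k$. Among all the cotangents which occur, only $\cot(\pi kc_{e'}/c_e)$ has a pole there. Indeed $k'j/k\notin\Z$ for $1\leq k'<k$, and $k'k/j\notin\Z$ for $1\leq k'\leq k$. If the coefficient of $z^2$ vanishes, then $m_{e,k,+}+m_{e,k,-}=0$ by \eqref{eq:poles}. The coefficient of $z^3$ then has a double pole, unless $m_{e,k,+}=0$. This proves the claim.

We now require that $c$ avoid the zeros of all the countably many non-zero functions so obtained. Then no non-trivial integer combination of the $\omega_{e,k,\pm}(z)$ is $O(\delta)$ along a sequence $L\to\infty$.

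\subsection{Proof of Proposition~\ref{prop:bottom}.}

Suppose that resonances of the given type, of height at most $\mu(L)$, exist along a sequence $L\to\infty$. Passing to a subsequence, we may assume that the labels of their members, and the signs in the vanishing factor of \eqref{eq:relation}, do not depend on $L$.

\emph{Type $(m_1,\dots,m_p)$.} The real part of the relation involves exactly the eigenvalues above $1/4$. By \S\ref{ss:relations} there are none. So the relation is $\sum_jm_j'\sqrt{1/4-\lambda_j}=0$, where $1\leq j\leq2g-3$ and the integers $m_j'$ are not all zero. Letting $L\to\infty$ we get $\sum m_j'=0$, and then $\sum m_j'\lambda_j(1+o(1))=0$. This contradicts Lemma~\ref{lem:small}.

\emph{Cubic type.} By Lemma~\ref{lem:small} the eigenfunction $\phi$ has a label $(e,k,\pm)$. Rescale it so that $p_h=1$. Up to $O(\delta)$, the amplitudes in \eqref{eq:amplitude} are real-analytic functions $A_{e'}^\pm(z)$ near $z=0$. The function $\phi$ is bounded on $Y$, and its non-zero modes decay exponentially in the collars. In the variable $\eta$, the area form of the collar of $e'$ is $\ell_{e'}\,dx\,d\eta/\sin^2\eta$. Hence
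$$
\int\phi^3=\sum_{e'\in E}e^{c_{e'}L/2}\,A_{e'}^+(z)\big(I_1A_{e'}^+(z)^2+3I_2A_{e'}^-(z)^2\big)+O(L^3),
$$
where
$$
I_1=\int_0^\pi\frac{U_+^3\,d\eta}{\sin^2\eta},\qquad I_2=\int_0^\pi\frac{U_+U_-^2\,d\eta}{\sin^2\eta}.
$$
As $r\to0$ both integrals have positive limits, by dominated convergence and because $U_+>0$ at $r=0$.

Let $h'\sim h$. The elimination which gave \eqref{eq:Schur} shows that
$$
p_{h'}=z\,\omega_0\log2\,\cot c_{h'}\omega_0+O(z^2),\qquad p_{\bar h'}=O(z^2).
$$
The cotangent is not zero, since $c_{h'}/c_e$ is irrational. So $A^+_{e'}\not\equiv0$ for the edge $e'$ containing $h'$. Among all edges with $A^+_{e'}\not\equiv0$, take the one with the largest $c_{e'}$. Its term has modulus at least $e^{c_{e'}L/2}L^{-C}$, and it dominates all the others. Therefore $\int\phi^3\neq0$ for large $L$, a contradiction. \qed

\section{Proofs of Technical Lemmas.}\label{sec:technical}

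\subsection{Outline of the section.}

In \S\ref{ss:gluing} we solve the eigenvalue equation across a collar of complex length. In \S\ref{ss:variation} we bound the variation of an eigenvalue under pinching. Both arguments treat one Fourier mode at a time.

\subsection{Gluing across a collar (Lemma~\ref{lem:gluing}).}\label{ss:gluing}

On $Y$ the Laplacian of $M_\ell$ extends holomorphically in $\ell$. As an operator from $H^2$ to $L^2$ it differs from $\Delta$ by $O(\max|\ell_e|^2)$. It remains to write the matching conditions across one collar. We drop the index $e$.

Let $n\neq0$ and $k=2\pi|n|$. The mode solves $U''=(k^2-\lambda\rho_\ell)U$. We consider this equation on the complex segment from $1$ to $H/2$. On this segment $\re y$ increases, and $|\ell y|\leq\pi/2$. Hence $\rho_\ell=y^{-2}+O(|\ell|^2)$, and
$$
\int|\rho_\ell|\,|dy|=O(1),\qquad\int|\rho_\ell-y^{-2}|\,|dy|=O(|\ell|).
$$
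The vector $\mathbf u=e^{k(y-1)}(U,U'/k)$ satisfies
$$
\mathbf u'=k\begin{pmatrix}1&1\\1&1\end{pmatrix}\mathbf u-\frac{\lambda\rho_\ell}k\begin{pmatrix}0&0\\1&0\end{pmatrix}\mathbf u .
$$
The constant part generates contractions in the direction of decreasing $\re y$. By Gronwall's inequality, the propagator in that direction is bounded uniformly in $n$ and $\ell$.

The solutions which are symmetric and antisymmetric about $H/2$ are given by $\mathbf u(H/2)=(2,0)$ and $\mathbf u(H/2)=(0,-2)$. By \eqref{eq:Bessel}, the functions $K_n^-\pm w^{|n|}K_n^+$ have the same data at $H/2$, up to $O(|\ell|)$. They solve the equation with $y^{-2}$ in place of $\rho_\ell$. By Duhamel's formula the data at $y=1$ also agree up to $O(|\ell|)$. So the two solutions have
$$
(a,b)=(1,\pm w^{|n|})+O(|\ell|),
$$
uniformly in $n$. Let $t_\pm=b/a$ for these solutions. The exact matching conditions are
$$
b_{h,n}\pm e^{-2\pi in\tau}b_{\bar h,-n}=t_\pm\big(a_{h,n}\pm e^{-2\pi in\tau}a_{\bar h,-n}\big).
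$$
They have the required form and are holomorphic in $(s,\ell)$. The stated decay follows from the boundedness of $\mathbf u$.

Let $n=0$. The equation $U''+\lambda U/\sin^2\eta=0$, where $\eta=\ell y$, has the solutions $F_s=\eta^s(1+O(\eta^2))$ and $F_{1-s}$. Expand a solution in this basis at $\eta=0$, and in the reflected basis at $\eta=\pi$. Suppose that $s=s_*$. The Wronskian of $U$ and $\bar U$ is constant. So the vector of the two coefficients of $F_s$ has the same norm as the vector of the two coefficients of $F_{1-s}$. Hence, for $s$ near $s_*$, the former is obtained from the latter by a holomorphic matrix $C(s)$, which is unitary at $s_*$.

At $y=1$ the functions $\ell^{-s}F_s(\ell y)$ and $\ell^{s-1}F_{1-s}(\ell y)$ have the Cauchy data of $y^s$ and $y^{1-s}$, up to $O(|\ell|^2)$. The matching condition is therefore $b=(\ell^{2s-1}C(s)+O(|\ell|^2))a$. \qed

\subsection{Variation of eigenvalues (Lemma~\ref{lem:variation}).}\label{ss:variation}

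Along an analytic arc, $\mu$ coincides piecewise with analytic eigenvalue branches. So we may use the variation formula, with a normalized eigenfunction $u$.

On a collar put $\xi=\ell_e\cot\ell_ey$ and $\varrho=\xi^2+\ell_e^2$. The metric becomes $d\xi^2/\varrho+\varrho\,dx^2$, and its area form does not depend on $\ell_e$. By the collar theorem, the regions $|\xi|\leq3/2$ are embedded and disjoint for small $\ell$. Outside the regions $|\xi|\leq1$ the metric is smooth in the $\ell_e^2$. Hence
\begin{equation}\label{eq:Hadamard}
\frac{\partial\mu}{\partial(\ell_e^2)}\geq-\int_{|\xi|\leq1}\varrho^{-2}u_x^2\,d\xi\,dx-C\mu .
\end{equation}

A mode $u_n$, $n\neq0$, solves $-(\varrho u_n')'+k^2u_n/\varrho=\mu u_n$, where $k=2\pi|n|$. Let $\|u_n\|$ be its $L^2$ norm on $|\xi|\leq3/2$. Let $0\leq\chi\leq1$ be a cut-off function supported there and equal to $1$ on $|\xi|\leq1$. Put $m_j=\int\chi^2\varrho^{-j}|u_n|^2d\xi$. Multiplying the equation by $\chi^2\bar u_n/\varrho$ and integrating by parts, and using the Cauchy--Schwarz inequality, we get
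\begin{equation}\label{eq:Hardy}
k^2m_2\leq(\mu+2)m_1+C\|u_n\|^2,\qquad m_1^2\leq m_2\|u_n\|^2 .
\end{equation}
Thus $k^2m_2\leq C(1+\mu)^2\|u_n\|^2$, and \eqref{eq:Hadamard} gives $\partial\mu/\partial(\ell_e^2)\geq-C(1+\mu)^2$.

Let $\mu(t)$ be the value of $\mu$ when all lengths equal $t$. By the last inequality,
$$
(1+\mu(\ell))^{-1}\geq(1+\mu(t))^{-1}-Ct^2\quad\text{for }\ell\in(0,t]^E .
$$
Both assertions of the lemma follow once we show that $\nu=t^2\mu(t)$ tends to zero.

We have $t^2\varrho^{-2}u_x^2\leq|\nabla u|^2$. So \eqref{eq:Hadamard}, summed over the edges, gives $d\nu/d(t^2)\geq-C\nu$. Hence $\nu$ has a finite limit $\nu_0$, and $\mu\geq\nu_0t^{-2}-C$. Suppose that $\nu_0>0$. We claim that for some $c>0$, for all small $t$ and all $n\neq0$,
\begin{equation}\label{eq:spread}
t^2m_1\leq\Big(1-\frac c{\log(1/t)}\Big)\|u_n\|^2 .
\end{equation}
Together with \eqref{eq:Hadamard} and \eqref{eq:Hardy}, this gives $d\nu/d(t^2)\geq c'/(t^2\log(1/t))$. The right side is not integrable at $0$ with respect to $t^2$, which contradicts the existence of $\nu_0$. It remains to prove \eqref{eq:spread}.

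Suppose that $k^2>\nu_0$. Then \eqref{eq:Hardy} gives $t^2m_1\leq(\nu_0/k^2+o(1))\|u_n\|^2$, uniformly in $k$. This suffices, since $k$ takes discrete values.

Suppose that $k^2\leq\nu_0$. Here we need the logarithmic non-concentration of eigenfunctions on a closed geodesic, as in \cite{CP}. Put $\xi=t\sinh\varsigma$ and $V=(\cosh\varsigma)^{1/2}u_n$. Then $|u_n|^2d\xi=t|V|^2d\varsigma$, $t^2/\varrho=\cosh^{-2}\varsigma$, and
$$
V''+qV=0,\qquad q=q(0)+\kappa^2\tanh^2\varsigma,\qquad\kappa^2=k^2t^{-2}+1/4,
$$
where $-C\leq q(0)\leq C\kappa^2$. On $[\kappa^{-1/2},2]$ we have $q\geq c\kappa^2\varsigma^2$, $|q'|\leq C\kappa^2\varsigma$ and $|q''|\leq C\kappa^2$. So $|q'|q^{-3/2}$ and $\int|q^{-1/4}(q^{-1/4})''|\,d\varsigma$ are bounded there. By the Liouville--Green estimate \cite[Chapter~6]{Ol}, the quantity $q^{1/2}|V|^2+q^{-1/2}|V'|^2$ is comparable to a constant $\mathcal I$ on this interval.

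On $[0,\kappa^{-1/2}]$ the function $q$ differs by $O(\kappa)$ from $q(\kappa^{-1/2})\geq c\kappa$. By Gronwall's inequality the same comparison holds there, with $q$ frozen at that value. Therefore $|V|^2\leq C\mathcal I/(\kappa\varsigma+\kappa^{1/2})$ on $[0,2]$. The interior estimate for $V'$ gives $\int_1^2|V|^2\geq c\,\mathcal I/\kappa$. Hence
$$
\int_0^1|V|^2\,d\varsigma\leq C\log\kappa\int_1^2|V|^2\,d\varsigma .
$$
The same holds for negative $\varsigma$. So a fraction at least $c/\log(1/t)$ of the mass of $u_n$ lies in $|\varsigma|\geq1$, where $\cosh^{-2}\varsigma<1/2$. This proves \eqref{eq:spread}. \qed

\end{document}
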